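# Equilateral sets of polynomial size in every normed space, from latent Gaussian models with non-linear predictors

Claude

*Autonomous unpublished manuscript*

## Abstract

A subset of a normed space is equilateral if all its pairwise distances are equal. The size of the largest such set is a classical invariant, which also counts pairwise touching translates of a convex body. However, the best general lower bound known to us in dimension $n$ is $\exp(c\sqrt{\ln n})$, which leaves open whether the invariant must grow like a power of the dimension.

We show that it must. Every $n$-dimensional normed space contains an equilateral set of at least $cn^{1/11}(\ln n)^{-9/11}$ points. Every metric on that many points whose distances are sufficiently close to equal, within a polynomially small tolerance, also embeds isometrically.

The points are the posterior mode of a latent Gaussian model whose non-linear predictor lists the pairwise distances. A distance constraint that is slack at the mode plays no part in the linearised fit. We prove that deleting any one constraint changes the posterior by a large Kullback–Leibler divergence, and deduce that no constraint is slack for a suitable random prior mean.

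## 1 Introduction

Let $X=(\mathbb R^n,\|\cdot\|)$ be a normed space, and let $e(X)$ be the largest cardinality of an equilateral subset of $X$. Euclidean space has $e(X)=n+1$, and $\ell_\infty^n$ has $e(X)=2^n$. Petty (1971) proved that $e(X)\le 2^n$ always, and that $e(X)\ge4$ when $n\ge3$. Work on lower bounds has been guided by the question, associated with his name, of whether $e(X)\ge n+1$. This holds for several classes of norms, such as the permutation-invariant ones (Kobos, 2014).

However, much less has been established for arbitrary norms. Brass (1999) and Dekster (2000) proved that $e(X)$ tends to infinity with $n$, by an argument that gives $c(\ln n)^{1/3}$. Swanepoel and Villa (2008) obtained $\exp(c\sqrt{\ln n})$, the best general bound that we know of. The difficulty is exact equality, since *almost* equilateral sets of exponential size always exist (Arias-de-Reyna, Ball and Villa, 1998).

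Our approach can be phrased in the language of Bayesian computation. Lindgren et al. (2024) fit latent Gaussian models with non-linear predictors by seeking a point that is the mode of the model linearised at that same point. They assess the simplified model through Kullback–Leibler (K-L) divergences between posteriors. We use first-order optimality of the mode, together with a K-L comparison, as an existence argument.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Let $X$ be a real normed space of dimension $n\ge2$, and suppose that*
$$
2\le k\le c\Big(\frac{n}{\ln^9 n}\Big)^{1/11},\qquad 1\le r_{ij}\le 1+\frac{c}{k^4\ln^2 n}\quad(1\le i<j\le k).
$$
*Then there are $u_1,\dots,u_k\in X$ with $\|u_i-u_j\|=r_{ij}$ for all $i<j$. In particular,*
$$
e(X)\ge \tfrac c2\, n^{1/11}(\ln n)^{-9/11}.
$$

This settles the question of polynomial growth. It does not decide the linear bound in Petty's question, and we do not expect the exponent to be optimal.

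### 1.1 A simple example

Take $X=\ell_\infty^n$ with $n=\binom k2$, and assign one coordinate to each pair $i<j$. In that coordinate, give the target point $m_i$ the value $1$, give $m_j$ the value $-1$, and give the other targets the value $0$. Now minimise the sum of squared Euclidean distances $\sum_l|u_l-m_l|^2$, subject to $\|u_i-u_j\|_\infty\le1$ for all pairs.

The problem separates over coordinates, and the solution replaces $\pm1$ by $\pm\frac12$. Every inequality then holds with equality. A convex optimisation problem has thus produced an exactly equilateral set. A general norm has no useful coordinates, so we will draw the targets at random.

Section 2 describes the model, states the two estimates behind Theorem 1 and deduces the theorem from them. Section 3 compares the K-L estimate with an exact calculation, Section 4 gives geometric consequences, and Section 5 discusses related methods. The estimates are proved in full in the Supplementary Information.

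## 2 Equilateral sets as posterior modes

### 2.1 The classic method

Earlier general bounds first find a subspace close to a model space, and then correct an equilateral set of that model space. Brass and Dekster use the almost Euclidean subspaces given by Dvoretzky's theorem. Swanepoel and Villa also treat subspaces close to $\ell_\infty^k$, by Brouwer's fixed point theorem. They then apply the dichotomy of Alon and Milman (1983), which supplies one of the two kinds of subspace in dimension $\exp(c\sqrt{\ln n})$.

That dichotomy is sharp, as $\ell_p^n$ with $p\approx\sqrt{\ln n}$ shows. We therefore work in the whole space.

### 2.2 The latent Gaussian model

Write $B$ for the unit ball of $X$, $\|\cdot\|_*$ for the dual norm and $|\cdot|$ for the Euclidean norm. The standard Gaussian measure in any dimension is $\gamma$, and $z\sim\mathsf N(0,I_n)$. By result (R1) of Supplement A, we may choose coordinates so that
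$$
\mathsf E\|z\|_*\le \frac n{16},\qquad \mathsf E\|z\|\le L,\qquad\text{where } L=C\ln n\ge1 \tag{1}
$$
and $C$ is an absolute constant. These coordinates are used from now on.

The latent vector is $u=(u_1,\dots,u_k)\in\mathbb R^N$, with $N=nk$. The prior and the non-linear predictor are
$$
u\sim\mathsf N(m,I_N),\qquad \widetilde\eta_{ij}(u)=\|u_i-u_j\|.
$$
For each pair we make the censored observation $\widetilde\eta_{ij}(u)\le r_{ij}$. The posterior is therefore the prior conditioned on the closed convex set
$$
K(r)=\{u:\widetilde\eta_{ij}(u)\le r_{ij}\text{ for all }i<j\}.
$$
The *reduced model* omits the observation for one pair $ij$, and its constraint set is $K_{ij}(r)\supset K(r)$. When all the radii equal $1$ we write $K$ and $K_{ij}$.

The posterior mode $\widehat u(m)$ is the Euclidean projection of $m$ onto $K(r)$. We call the pair $ij$ *slack at $m$* if $\widetilde\eta_{ij}(\widehat u(m))<r_{ij}$. Our aim is to find an $m$ at which no pair is slack.

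### 2.3 Linearisation at the mode

The mode is characterised by first-order information at the mode itself, and a slack observation contributes none. To quantify this, define
$$
F(m)=\tfrac12\operatorname{dist}(m,K(r))^2,\qquad F_{ij}(m)=\tfrac12\operatorname{dist}(m,K_{ij}(r))^2,
$$
using Euclidean distances. At a point where $ij$ is slack, these two functions have the same linearisation.

**Lemma 1.** *Suppose that $ij$ is slack at $m_0$, and put*
$$
\overline F(m)=F(m_0)+\langle m_0-\widehat u(m_0),\,m-m_0\rangle .
$$
*Then, for every $m$,*
$$
\overline F(m)\le F_{ij}(m)\le F(m)\le\overline F(m)+\tfrac12|m-m_0|^2 .
$$

*Proof.* Put $u_*=\widehat u(m_0)$ and $a=m_0-u_*$. The sets $K(r)$ and $K_{ij}(r)$ coincide near $u_*$. For any $v\in K_{ij}(r)$, an initial part of the segment from $u_*$ to $v$ therefore lies in $K(r)$. Optimality of $u_*$ gives $\langle a,v-u_*\rangle\le0$, so
$$
\tfrac12|m-v|^2\ge\langle a,m-v\rangle-\tfrac12|a|^2\ge\langle a,m-u_*\rangle-\tfrac12|a|^2=\overline F(m).
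$$
This proves the first inequality. The second follows from $K(r)\subset K_{ij}(r)$. The last expression in the statement equals $\frac12|m-u_*|^2$, which proves the third. ∎

### 2.4 Accuracy of the reduced model

One observation out of $\binom k2$ might be almost implied by the others. The next result excludes this for every norm. Let $p=\gamma(\cdot\mid K)$ and $p_{ij}=\gamma(\cdot\mid K_{ij})$ be the full and reduced posteriors for $m=0$ and unit radii.

**Theorem 2.** *Assume (1), $n\ge6$ and $k\ge2$. For every pair $ij$,*
$$
\mathsf D_{\mathsf{KL}}(p\,\|\,p_{ij})=\ln\frac{\gamma(K_{ij})}{\gamma(K)}\ \ge\ g:=\frac{n}{2^{17}k^3L^2}.
$$

The proof, in Supplement B, studies one sweep of the Gibbs sampler for $p$. If the divergence were small, the sweep would nearly preserve a certain centre of the configuration. A small common translation of all the points could then be recovered from the movement of that centre. An entropy calculation shows that such a translation cannot be recovered.

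### 2.5 Well-posedness and the choice of prior mean

The mode is unique and continuous in $m$. The choice $m=0$ is of no use, since the mode is then $0$. We draw $m$ instead from a softened version of the posterior,
$$
\nu(\mathrm dm)\propto\exp\{-F(m)/s^2\}\,\gamma(\mathrm dm).
$$

**Theorem 3.** *In the setting of Theorem 2, suppose that $g\ge4k$ and that $1\le r_{ij}\le1+g/(8N)$ for all pairs. Set $s=g/(32LN)$. Then, for every pair $ij$,*
$$
\nu\{m: ij\text{ is slack at }m\}\le\exp\Big(-\frac{n}{2^{62}k^{11}L^8}\Big).
$$

The proof, in Supplement C, combines Lemma 1 with Theorem 2.

*Proof of Theorem 1.* If $c$ is small enough, the hypotheses give $k\le n$ and
$$
n\ge2^{63}k^{11}L^8\ln k,\qquad r_{ij}-1\le\frac1{2^{20}k^4L^2}=\frac g{8N}.
$$
In particular $n\ge6$ and $g\ge4k$. By Theorem 3, each pair is slack with probability at most $k^{-2}$. With probability at least $\frac12$ no pair is slack, and then the blocks of $\widehat u(m)$ have the required distances. The bound on $e(X)$ follows by taking $r_{ij}=1$ and the largest admissible $k$, or from $e(X)\ge2$ if no $k$ is admissible. ∎

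## 3 Method checking

The divergence in Theorem 2 can be computed exactly for $\ell_\infty^n$ if the Gaussian prior is replaced by Lebesgue measure modulo common translations. This calculation is not used in the proofs.

In one coordinate, the configurations of $l$ points with range at most $R$ have volume $lR^{l-1}$. The full model therefore has volume $k$ per coordinate. In the reduced model, suppose that the other $k-2$ points have range $R$. Then $u_i$ and $u_j$ vary independently over an interval of length $2-R$. For $k\ge4$ the volume is
$$
\int_0^1(k-2)(k-3)R^{k-4}(2-R)^2\,\mathrm dR=k+\frac2{k-1}.
$$
The divergence is thus $n\ln\{1+2/(k(k-1))\}$, of order $n/k^2$. Theorem 2 gives the same dependence on $n$ up to logarithms, with one more power of $k$.

## 4 Examples

### 4.1 Pairwise touching translates

Let $T\subset\mathbb R^n$ be any convex body, not necessarily symmetric, and take the norm with unit ball $T-T$. The translates $T+x$ and $T+y$ meet exactly when $\|x-y\|\le1$. Their interiors meet exactly when $\|x-y\|<1$. By Theorem 1, every convex body has at least $\frac c2 n^{1/11}(\ln n)^{-9/11}$ translates that have disjoint interiors and touch pairwise.

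### 4.2 Prescribed contact graphs

Let $G$ be any graph on $k$ vertices, with $k$ as in Theorem 1. Take $r_{ij}=1$ on the edges of $G$, and an admissible value larger than $1$ on the other pairs. The resulting translates of $T$ form a packing whose contact graph is exactly $G$. Likewise, $G$ is an induced unit distance graph in every $n$-dimensional normed space.

## 5 Discussion

### 5.1 Other methods and sources

The closest earlier result is that of Swanepoel and Villa (2008). Nearly equal prescribed distances were studied by Dekster (2000). In Lindgren et al. (2024) there are analogues of the model formulation, the first-order description of the mode, and the K-L comparison of posteriors.

Several devices in the proofs are borrowed. Deriving concentration from the Prékopa–Leindler inequality goes back to Maurey (1991), and was used for normed spaces by Arias-de-Reyna, Ball and Villa (1998). The forward and backward martingale decomposition is that of Lyons and Zheng (1988). The Gaussian shift estimate is used as in Talagrand's proof of the dual Sudakov inequality (Ledoux and Talagrand, 1991). Optimising a randomly perturbed posterior is a known sampling technique (Bardsley et al., 2014).

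### 5.2 Future improvements

The argument succeeds when $g^3$ exceeds $n^2k^2$ by logarithmic factors. A version of Theorem 2 with the order $n/k^2$ found in Section 3 would therefore raise the exponent from $1/11$ to $1/8$. A further loss occurs in Supplement C, where the increase in mass caused by softening is charged to the full model but not credited to the reduced model. The true order of $\min_Xe(X)$ is not determined here.

## References

Alon, N. and Milman, V. D. (1983). Embedding of $\ell_\infty^k$ in finite dimensional Banach spaces. *Israel J. Math.* 45, 265–280.

Arias-de-Reyna, J., Ball, K. and Villa, R. (1998). Concentration of the distances in finite dimensional normed spaces. *Mathematika* 45, 245–252.

Bardsley, J. M., Solonen, A., Haario, H. and Laine, M. (2014). Randomize-then-optimize: a method for sampling from posterior distributions in nonlinear inverse problems. *SIAM J. Sci. Comput.* 36, A1895–A1910.

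Brass, P. (1999). On equilateral simplices in normed spaces. *Beiträge Algebra Geom.* 40, 303–307.

Caffarelli, L. A. (2000). Monotonicity properties of optimal transportation and the FKG and related inequalities. *Comm. Math. Phys.* 214, 547–563.

Dekster, B. V. (2000). Simplexes with prescribed edge lengths in Minkowski and Banach spaces. *Acta Math. Hungar.* 86, 343–358.

Figiel, T. and Tomczak-Jaegermann, N. (1979). Projections onto Hilbertian subspaces of Banach spaces. *Israel J. Math.* 33, 155–171.

Kobos, T. (2014). Equilateral dimension of certain classes of normed spaces. *Numer. Funct. Anal. Optim.* 35, 1340–1358.

Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces.* Springer.

Lindgren, F., Bachl, F., Illian, J., Suen, M. H., Rue, H. and Seaton, A. E. (2024). inlabru: software for fitting latent Gaussian models with non-linear predictors. arXiv:2407.00791.

Lyons, T. J. and Zheng, W. (1988). A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158, 249–271.

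Maurey, B. (1991). Some deviation inequalities. *Geom. Funct. Anal.* 1, 188–197.

Petty, C. M. (1971). Equilateral sets in Minkowski spaces. *Proc. Amer. Math. Soc.* 29, 369–374.

Pisier, G. (1989). *The Volume of Convex Bodies and Banach Space Geometry.* Cambridge University Press.

Swanepoel, K. J. and Villa, R. (2008). A lower bound for the equilateral number of normed spaces. *Proc. Amer. Math. Soc.* 136, 127–131.

# Supplementary Information

## A Preliminary results

### A.1 Results from the literature

**(R1)** There is an absolute constant $C_0$ such that every norm on $\mathbb R^n$, $n\ge2$, satisfies
$$
\mathsf E\|z\|\cdot\mathsf E\|z\|_*\le C_0\,n\ln n
$$
after a suitable linear change of coordinates (Figiel and Tomczak-Jaegermann, 1979; Pisier, 1989, Chapters 2–3). Rescaling the coordinates gives (1).

**(R2)** Let $0<\tau<1$, and let $f,f_0,f_1\ge0$ be measurable functions with $f((1-\tau)x+\tau y)\ge f_0(x)^{1-\tau}f_1(y)^\tau$ for all $x,y$. Then
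$$
\int f\ge\Big(\int f_0\Big)^{1-\tau}\Big(\int f_1\Big)^\tau .
$$
This is the Prékopa–Leindler inequality (see Pisier, 1989, Chapter 1). It implies that $\gamma$ is a log-concave measure.

**(R3)** If $P\subset\mathbb R^n$ is closed and convex with non-empty interior, then $\mathsf N(a,I_n)$ conditioned on $P$ is the law of $T(z)$, where $T:\mathbb R^n\to P$ is $1$-Lipschitz and is the gradient of a convex function (Caffarelli, 2000).

We also use the Gaussian Poincaré inequality, Gaussian integration by parts, and the elementary rules for differential entropy $h$ and mutual information $\mathsf I$. In particular, if a random vector $W\in\mathbb R^n$ with finite second moment lies in a set $P$, non-negativity of the K-L divergence gives
$$
h(W)\le\ln\gamma(P)+\tfrac12\mathsf E|W|^2+\tfrac n2\ln(2\pi), \tag{2}
$$
with equality when $W\sim\gamma(\cdot\mid P)$.

### A.2 Enlarging the radii

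**Lemma 2.** *If the radii $r_{ij}\ge1$ have average $\bar r$, then $\gamma(K(r))\le\bar r^{\,N}\gamma(K)$.*

*Proof.* We have $(1-\tau)K(r)+\tau K(r')\subset K((1-\tau)r+\tau r')$. By (R2), $\ln\gamma(K(r))$ is concave in $r$. It is also invariant under permutations of the $k$ points. Averaging over permutations gives $\gamma(K(r))\le\gamma(\bar rK)$. The substitution $u=\bar rv$ gives $\gamma(\bar rK)\le\bar r^{\,N}\gamma(K)$. ∎

### A.3 Means of truncated Gaussian distributions

**Lemma 3.** *Let $P$ be as in (R3), let $\pi_a$ be $\mathsf N(a,I_n)$ conditioned on $P$, and let $b(a)$ be its mean.*

1. *If a distribution $\rho$ has mean $b_\rho$, then $|b_\rho-b(0)|^2\le2\,\mathsf D_{\mathsf{KL}}(\rho\,\|\,\pi_0)$.*
2. *If $P\subset x+B$ for some $x$, then $\mathsf E|b(tz)-b(0)|^2\le t^2\,\mathsf E\|z\|_*$ for all real $t$.*

*Proof.* The function $\Lambda(a)=\ln\int_Pe^{\langle a,y\rangle}\gamma(\mathrm dy)$ has gradient $b(a)$, and its Hessian is the covariance matrix $\Sigma_a$ of $\pi_a$. By (R3) and the Poincaré inequality, $0\preceq\Sigma_a\preceq I_n$. For every $a$,
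$$
\mathsf D_{\mathsf{KL}}(\rho\,\|\,\pi_0)\ge\langle a,b_\rho\rangle-\Lambda(a)+\Lambda(0)\ge\langle a,b_\rho-b(0)\rangle-\tfrac12|a|^2 ,
$$
where the first inequality is $\mathsf D_{\mathsf{KL}}(\rho\,\|\,\pi_a)\ge0$. Taking $a=b_\rho-b(0)$ proves part 1.

For part 2, let $T$ be the map in (R3). Almost everywhere, its Jacobian $DT$ is symmetric with eigenvalues in $[0,1]$. The Poincaré inequality and integration by parts give, for every $a$,
$$
\operatorname{tr}\Sigma_a\le\mathsf E\operatorname{tr}\big(DT(z)^2\big)\le\mathsf E\operatorname{tr}DT(z)=\mathsf E\langle T(z)-x,z\rangle\le\mathsf E\|z\|_* .
$$
Next, $b(a)-b(0)=Sa$, where $S=\int_0^1\Sigma_{\lambda a}\,\mathrm d\lambda$ satisfies $0\preceq S\preceq I_n$. Hence $|b(a)-b(0)|^2\le\langle b(a)-b(0),a\rangle$. Setting $a=tz$ and integrating by parts again,
$$
\mathsf E|b(tz)-b(0)|^2\le t^2\,\mathsf E\operatorname{tr}\Sigma_{tz}\le t^2\,\mathsf E\|z\|_*. \qquad∎
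$$

## B Proof of Theorem 2

The equality in the theorem holds because $p$ is $p_{ij}$ conditioned on $K$. By symmetry the divergence is the same for every pair, and we denote it by $\Delta$.

For a configuration $u$ and a radius $R$, put
$$
P_i(u,R)=\bigcap_{l\ne i}(u_l+RB),\qquad q_i(u,R)=\gamma(P_i(u,R)).
$$
These depend only on $u_{-i}$, the blocks other than $u_i$. Under $p$ we have $q_i(u,1)>0$ almost surely, and the conditional law of $u_i$ given $u_{-i}$ is $\gamma(\cdot\mid P_i(u,1))$. Define the *centre* $\beta(u)$ to be the mean of $\gamma(\cdot\mid P_k(u,1))$. Under $p$ it equals $\mathsf E[u_k\mid u_{-k}]$, so it is square integrable.

Let $U=U^0\sim p$. For $i=1,\dots,k$, obtain $U^i$ from $U^{i-1}$ by redrawing block $i$ from its conditional law, and put $V=U^k$. Thus
$$
U^i=(V_1,\dots,V_i,U_{i+1},\dots,U_k),
$$
and each $U^i$ has law $p$. Finally, let $z\sim\mathsf N(0,I_n)$ be independent of the sweep, and set
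$$
t=\frac1{32kL},\qquad Y=(V_1+tz,\dots,V_k+tz).
$$

### B.1 Movement of the centre

We show that
$$
\mathsf E|\beta(V)-\beta(U)|^2\le8k\Delta. \tag{3}
$$

Fix $i<k$. Under $p_{ik}$, the conditional law of $u_k$ given $u_{-k}$ is $\gamma$ conditioned on $\bigcap_{l\ne i,k}(u_l+B)$. Its mean $\beta^{(i)}(u)$ does not depend on $u_i$. By the chain rule, the $p$-average of the K-L divergence between the two conditional laws of $u_k$ is at most $\Delta$. Part 1 of Lemma 3 therefore gives $\mathsf E_p|\beta-\beta^{(i)}|^2\le2\Delta$.

Put $d_i=\beta-\mathsf E_p[\beta\mid u_{-i}]$. Conditional expectation is the best $L^2$ approximation by a function of $u_{-i}$, so $\mathsf E_p|d_i|^2\le2\Delta$ for $i<k$. Also $d_k=0$. Since $U^i$ and $U^{i-1}$ agree outside block $i$,
$$
\beta(V)-\beta(U)=\sum_{i=1}^k d_i(U^i)-\sum_{i=1}^k d_i(U^{i-1}).
$$

By construction, $\mathsf E[d_i(U^i)\mid U^0,\dots,U^{i-1}]=0$. The pair $(U^{i-1},U^i)$ is exchangeable, so the Markov property also gives $\mathsf E[d_i(U^{i-1})\mid U^i,\dots,U^k]=0$. Each sum therefore has orthogonal terms, and $L^2$ norm at most $\sqrt{2k\Delta}$. This proves (3).

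### B.2 Information about the translation

We show that
$$
\mathsf I(z;Y\mid U)<n\ln2. \tag{4}
$$

The distribution $p$ and its marginals have bounded densities and finite second moments. Hence $h(V\mid U)=\sum_i h(U_i\mid U_{-i})$ is finite, and
$$
\mathsf I(z;Y\mid U)=h(Y\mid U)-h(V\mid U).
$$
Put $J=\lceil\|z\|/L\rceil$ and $\delta=tLJ$, so that $\|tz\|\le\delta$. By (1), $\mathsf EJ\le2$. Comparison with the distribution $(2^{-j})_{j\ge1}$ shows that $J$ has Shannon entropy at most $2\ln2$. The chain rule gives
$$
\mathsf I(z;Y\mid U)\le2\ln2+\sum_{i=1}^k\big\{h(Y_i\mid Y_{<i},U,J)-h(V_i\mid V_{<i},U)\big\}. \tag{5}
$$

Consider the hybrid configuration $H^i=(Y_1,\dots,Y_{i-1},U_i,\dots,U_k)$. For $l<i$ we have $\|Y_i-Y_l\|\le1$, and for $l>i$ we have $\|Y_i-U_l\|\le1+\delta$. Corresponding blocks of $H^i$ and $U^{i-1}$ differ by at most $\delta$ in norm. Thus
$$
Y_i\in P_i(H^i,1+\delta)\subset P_i(U^{i-1},1+2\delta).
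$$
The first of these sets is determined by $(Y_{<i},U,J)$. We apply (2) conditionally to $Y_i$, and its equality case conditionally to $V_i$. Since $\mathsf E|Y_i|^2=\mathsf E|V_i|^2+t^2n$, the $i$th summand in (5) is at most
$$
\mathsf E\ln\frac{q_i(U^{i-1},1+2\delta)}{q_i(U^{i-1},1)}+\frac{t^2n}2. \tag{6}
$$

The variable $\delta$ is independent of $U^{i-1}\sim p$. For fixed $\delta$, let $r'$ equal $1+2\delta$ on the $k-1$ pairs containing $i$, and $1$ on the other pairs. Its average is $1+4\delta/k$. Under $p$, the density of $u_{-i}$ with respect to $\gamma$ is $q_i(u,1)/\gamma(K)$ where the constraints among those blocks hold, and zero elsewhere. Lemma 2 therefore gives
$$
\mathsf E_p\frac{q_i(u,1+2\delta)}{q_i(u,1)}\le\frac{\gamma(K(r'))}{\gamma(K)}\le\Big(1+\frac{4\delta}k\Big)^{nk}\le e^{4\delta n}.
$$
By Jensen's inequality, the first term of (6) is at most $4n\,\mathsf E\delta\le8tLn$. Substituting into (5),
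$$
\mathsf I(z;Y\mid U)\le2\ln2+8ktLn+\frac{kt^2n}2\le2\ln2+\frac n4+\frac n{4096}.
$$
For $n\ge6$ this is less than $0.51n$, which proves (4).

### B.3 Recovering the translation

Suppose that $\Delta<g$. Since $g=t^2n/(128k)$, inequality (3) gives
$$
\mathsf E|\beta(V)-\beta(U)|^2\le t^2n/16. \tag{7}
$$

Condition on $V$, and let $b$ be the mean function of Lemma 3 for $P=P_k(V,1)\subset V_1+B$. We have $P_k(Y,1)=P+tz$, so
$$
\beta(V)=b(0),\qquad\beta(Y)=tz+b(-tz).
$$
Part 2 of Lemma 3, together with (1), gives
$$
\mathsf E|\beta(Y)-\beta(V)-tz|^2\le t^2n/16. \tag{8}
$$

The estimator $\widehat z=(\beta(Y)-\beta(U))/t$ is a function of $(Y,U)$. By (7), (8) and the triangle inequality in $L^2$, it satisfies $\mathsf E|\widehat z-z|^2\le n/4$. The Gaussian distribution maximises entropy for a given second moment, so
$$
\mathsf I(z;Y\mid U)=h(z)-h(z-\widehat z\mid Y,U)\ge\frac n2\ln(2\pi e)-\frac n2\ln\frac{2\pi e}4=n\ln2 .
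$$
This contradicts (4). Hence $\Delta\ge g$. ∎

## C Proof of Theorem 3

Fix a pair $ij$, and let $\Omega$ be the open set of prior means at which it is slack. Define
$$
A=\int e^{-F/s^2}\,\mathrm d\gamma,\qquad A_{ij}=\int e^{-F_{ij}/s^2}\,\mathrm d\gamma .
$$

### C.1 The probability of a common linearisation

We show that
$$
\nu(\Omega)\le(A/A_{ij})^{s^2}. \tag{9}
$$

Put $\tau=s^2/(1+s^2)$. Let $m_0\in\Omega$ and $m_1\in\mathbb R^N$, and put $m=(1-\tau)m_0+\tau m_1$. The function $\overline F$ in Lemma 1 is affine and equals $F(m_0)$ at $m_0$. That lemma therefore gives
$$
F(m)\le(1-\tau)F(m_0)+\tau F_{ij}(m_1)+\tfrac12\tau^2|m_1-m_0|^2 .
$$
We also have the identity
$$
\tfrac12|m|^2=\tfrac12(1-\tau)|m_0|^2+\tfrac12\tau|m_1|^2-\tfrac12\tau(1-\tau)|m_1-m_0|^2 .
$$
Define $\psi=\frac12|\cdot|^2+F/s^2$ and $\psi_{ij}=\frac12|\cdot|^2+F_{ij}/s^2$. Since $\tau^2/s^2=\tau(1-\tau)$, the Gaussian curvature cancels the linearisation error, and
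$$
\psi(m)\le(1-\tau)\psi(m_0)+\tau\psi_{ij}(m_1).
$$
Applying (R2) with $f=e^{-\psi}$, $f_0=\mathbf 1_\Omega e^{-\psi}$ and $f_1=e^{-\psi_{ij}}$ gives
$$
A\ge(\nu(\Omega)A)^{1-\tau}A_{ij}^\tau .
$$
This is (9), because $\tau/(1-\tau)=s^2$.

### C.2 The effect of softening

The function $F_{ij}$ vanishes on $K_{ij}(r)\supset K_{ij}$. By Theorem 2,
$$
A_{ij}\ge\gamma(K_{ij})\ge e^g\gamma(K). \tag{10}
$$

To bound $A$, let $S=(2LB)^k\subset\mathbb R^N$. Markov's inequality and (1) give $\gamma(S)\ge2^{-k}$. As $S$ is symmetric, every $a\in\mathbb R^N$ satisfies
$$
\gamma(S+a)=e^{-|a|^2/2}\int_S\cosh\langle a,y\rangle\,\gamma(\mathrm dy)\ge2^{-k}e^{-|a|^2/2}.
$$
Take $a=(\widehat u(m)-m)/s$, and let $w\sim\mathsf N(0,I_N)$. Then
$$
e^{-F(m)/s^2}\le2^k\,\mathsf P\{m+sw\in K(r)+sS\}.
$$

Since $4Ls=g/(8N)$, the triangle inequality gives $K(r)+sS\subset\lambda K$ with $\lambda=1+g/(4N)$. If $m\sim\gamma$ independently of $w$, then $m+sw\sim\mathsf N(0,(1+s^2)I_N)$. The set $K$ is convex and contains $0$, so integration over $m$ and Lemma 2 give
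$$
A\le2^k\gamma\Big(\frac{\lambda}{\sqrt{1+s^2}}K\Big)\le2^k\gamma(\lambda K)\le2^ke^{g/4}\gamma(K)\le e^{g/2}\gamma(K), \tag{11}
$$
where the last step uses $g\ge4k$.

Combining (9), (10) and (11), we obtain $\nu(\Omega)\le\exp(-s^2g/2)$. Finally,
$$
\frac{s^2g}2=\frac{g^3}{2^{11}L^2n^2k^2}=\frac n{2^{62}k^{11}L^8}. \qquad∎
$$
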